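# On Sparse Recovery with Few Rounds of Adaptivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many linear measurements are needed for $\ell_2/\ell_2$ $k$-sparse recovery in $\mathbb R^n$ when they must be chosen in $R$ rounds. For every fixed approximation factor, every $k\le n/3$, and every $R$ with $R^R\le\ln(n/k)$, the answer is
$$\Theta\big((k+R)\log^{1/R}(n/k)\big).$$
For constant $R$ this closes both gaps left by Kamath and Price, whose lower bound needs $k<2^{\log^{1/R}(n/k)}$ and whose upper bound loses a factor $\log^*k$. For growing $R$ it shows that the costs of sparsity and of rounds add rather than multiply. We also prove that any scheme with $O(k)$ measurements needs $\log^{\Omega(1)}(n/k)$ rounds.

## 1 Introduction

Sparse recovery is the task of approximating a vector $x\in\mathbb R^n$ from a short linear sketch. The error should be comparable to $\|x_{-k}\|_2$, where $x_{-k}$ is $x$ with its $k$ largest-magnitude entries set to zero. If the sketch is chosen in advance, then $\Theta(k\log(n/k))$ measurements are necessary and sufficient [GLPS12, PW11].

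Fewer measurements suffice if later ones may depend on earlier answers. Indyk, Price and Woodruff [IPW11] gave a scheme with $O(k\log\log(n/k))$ measurements. They also gave one with $O(kr\log^{1/r}(n/k))$ measurements in $O(r\log^*k)$ rounds. Nakos, Shi, Woodruff and Zhang [NSWZ18] obtained $O(k\log\log n)$ measurements in $O(\log\log n)$ rounds. In the other direction, Price and Woodruff [PW13] showed that $R$ rounds require $\Omega(R\log^{1/R}n)$ measurements, already for $k=1$.

The work closest to ours is that of Kamath and Price [KP19]. For constant $R$ they proved an upper bound of $O(k\log^{1/R}(n/k)\log^*k)$. They also proved a lower bound of $\Omega(k\log^{1/R}(n/k))$, provided that $k<2^{\log^{1/R}(n/k)}$. The proviso excludes polynomial sparsity. For $k=\sqrt n$, none of these results rules out a scheme with two rounds and $O(k)$ measurements.

### 1.1 Our Contributions

We study the tradeoff between rounds and measurements at all sparsities. Throughout, $n\ge3k$ and
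$$L=\ln(n/k).$$
We fix an arbitrary $\varepsilon>0$. Hidden constants may depend on $\varepsilon$, but never on $n$, $k$ or $R$.

**Definition ($(m,R)$-recovery scheme).** An *$(m,R)$-recovery scheme* is a randomized, measurable procedure with round sizes $m_1+\dots+m_R=m$. In round $r$ it chooses an $m_r\times n$ matrix $A_r$, based on its coins and the earlier answers, and receives $A_rx$. For every $x\in\mathbb R^n$, its output $\hat x$ must satisfy
$$\Pr\big[\|\hat x-x\|_2\le(1+\varepsilon)\|x_{-k}\|_2\big]\ge3/4 .$$

We write $m_R(n,k)$ for the least $m$ for which such a scheme exists.

### 1.2 Motivation

A round corresponds to a pass over a data stream, a synchronization among servers, or a reconfiguration of a sensor. In these settings a round can cost far more than a measurement, so the case of few rounds is the relevant one.

The problem is also a direct-sum question. Recovering $k$ entries resembles $k$ separate searches, and one search costs $\Omega(RL^{1/R})$ measurements. We show that, for constant $R$, combining the searches saves only a constant factor. For growing $R$, about $R$ searches can be run for the price of one.

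### 1.3 Our Results

**Theorem 1.** *If $R^R\le L$, then $m_R(n,k)=\Theta\big((k+R)L^{1/R}\big)$. For every $R$,*
$$m_R(n,k)=O\big((k+R)\max\{R,L^{1/R}\}\big).$$

In particular, $m_R(n,k)=\Theta(kL^{1/R})$ for each constant $R$ and all $k\le n/3$, since the case of bounded $L$ is trivial. Our second theorem has no restriction on $R$.

**Theorem 2.** *If a $(tk,R)$-recovery scheme exists, then $\ln L=O\big(t\ln(2t)\ln(2R)\big)$.*

Thus $O(k)$ measurements require $L^{\Omega(1)}$ rounds. A lower bound of the form $kL^{1/R}$ could give only $\Omega(\log L)$ rounds. The table summarizes our bounds, with $\Lambda=\ln L$ large in the last row.

| Rounds | Sparsity | Upper bound | Sec | Lower bound | Sec |
|---|---|---|---|---|---|
| constant | all $k$ | $O(kL^{1/R})$ | 3 | $\Omega(kL^{1/R})$ | 4 |
| $R^R\le L$ | all $k$ | $O((k+R)L^{1/R})$ | 3 | $\Omega((k+R)L^{1/R})$ | 4 |
| $2\Lambda/\ln\Lambda\le R\le\Lambda^{O(1)}$ | $k\ge\Lambda$ | $O(k\Lambda/\ln\Lambda)$ | 3 | $\Omega(k\Lambda/\ln^2\Lambda)$ | 5 |

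The last row is not tight. Also, our decoder uses exhaustive search, so we make no claim about running time.

Parts of our proofs resemble a pair of ideas that Krishnan, Mohanty and Woodruff [KMW18] used to sketch $q\to p$ norms. Their upper bound makes a sketch reliable enough to test exponentially many candidates. Their lower bound plants Gaussian variance at a random position, and uses that the positions share a total weight equal to the number of measurements.

The scheme has three steps.

1. As in [IPW11, KP19], each round confines the large entries to smaller random cells. This raises the signal-to-noise ratio for the next round.
2. We shrink different cells at slightly different rates. After $r$ rounds, the logarithms of their signal-to-noise ratios span about $r$ scales.
3. We measure all cells with one Gaussian sketch and enumerate the candidates, counting them separately at each distance from the truth. The count is dominated by a single scale, so all the scales share the same measurements.

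The third step is a form of superposition coding [Cov72, JB14], with a decoder in the style of [CDD09]. The lower bound techniques are explained in Section 4.1.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean norm. A Gaussian matrix has independent $\mathcal N(0,1)$ entries.

**Definition (mass).** The *mass* of a vector $v$ is $\mu(v)=\sum_i\min\{1,v_i^2\}$.

We use three immediate properties of mass.

- A vector of mass at most $f$ is within distance $\sqrt f$ of a vector with at most $f$ nonzero entries.
- For $W\ge1$, we have $\mu(Wv)\le W^2\mu(v)$.
- For a Gaussian vector $\gamma$, we have $\mathbb E\min\{1,\langle\gamma,v\rangle^2\}\le\min\{1,\|v\|^2\}\le\mu(v)$.

By the binomial theorem, for $0<z\le1$,
$$\sum_{s\le F}\binom Ms\le z^{-F}e^{zM}.\tag{1}$$
For every matrix $B$ and vector $u$, least squares gives
$$u^\top(\mathrm{Id}+BB^\top)^{-1}u=\min\{\|\gamma\|^2+\|e\|^2:\ u=B\gamma+e\}.\tag{2}$$

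**Lemma 3** ([CD05]; see [HMT11, Proposition A.3]). *Let $G$ be an $m\times d$ Gaussian matrix with $m\ge4$ and $d\le m/2$. For $0<\delta\le1/(2e)$,*
$$\Pr[\sigma_{\min}(G)\le\delta\sqrt m]\le(2e\delta)^{m/2}.$$

The next three lemmas are proved in Appendix A. The first is the enumeration principle. It allows the number of candidates to grow with their distance from the truth.

**Lemma 4.** *Fix $u\in\mathcal K\subseteq\mathbb R^M$, a number $\eta>0$, and a vector $y$ with $\|y-u\|\le\eta$. Let $a\ge2$ and $i_0\ge7$ be integers. Suppose that for every integer $i\ge i_0$, the set*
$$\{v-u:\ v\in\mathcal K,\ \|v-u\|\le e^{i+1}\eta\}$$
*lies in a union of at most $e^{ai}$ subspaces of dimension at most $a$. Let $G$ be Gaussian with $8a$ rows. Then from $G$, $Gy$, $\mathcal K$ and $\eta$ one can find a vector $v$ such that $\|v-y\|\le(e^{i_0}+1)\eta$ with probability at least $1-e^{-a}$.*

A standard correction step turns a bound on the norm of the error into a bound on each coordinate.

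**Lemma 5.** *Fix $y,v$ with $\|y-v\|\le E$. Let $G'$ be Gaussian with $m'$ rows, and put $\tilde y=v+G'^\top(G'y-G'v)/m'$. There is an absolute constant $c_0>0$ such that, for every coordinate $i$, every $0<\Delta\le E$ and every $s\ge1$,*
$$\Pr[|\tilde y_i-y_i|>s\Delta]\le2\exp(-c_0sm'\Delta^2/E^2).$$

We also need a version of a known estimate for the noise level (see [NSWZ18, Section 3]).

**Lemma 6.** *There are an absolute constant $C_0$ and a single random measurement $Y$ such that, with probability at least $0.99$, we have $kY^2\le\|x_{-k}\|^2$ and $\mu(x/Y)\le C_0k$. When $Y=0$, the second condition means that $x$ is $C_0k$-sparse.*

## 3 Recovery algorithms for few rounds

For $R=1$, the bound $O(kL)$ is the theorem of [GLPS12]. The upper bound in Theorem 1 therefore follows from the next statement.

**Theorem 7.** *Let $R\ge2$ and $T=\lceil\max\{R,L^{1/R}\}\rceil$. There is an $(O((k+R)T),R)$-recovery scheme.*

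### 3.1 The scheme

The first round includes the measurement $Y$ of Lemma 6. It also includes $O(k)$ Vandermonde measurements, which determine any $C_0k$-sparse vector and so handle the case $Y=0$.

If $Y\neq0$, divide all answers by $\delta|Y|$, where $\delta^2=\min\{1,\varepsilon/801\}$. This costs no extra round, because the first-round matrices will not depend on $Y$. On the event of Lemma 6 we may then assume
$$\mu(x)\le K:=\lceil C_0k/\delta^2\rceil,\qquad 801k\le\varepsilon\|x_{-k}\|^2.\tag{3}$$

Let $D$ be a sufficiently large constant depending on $\varepsilon$, and set
$$J=1300K,\qquad w=e^{DT},\qquad f=Kw^{-1/10}.$$
Hidden constants in the probability and expectation bounds of this section do not depend on $D$.

For $r\ge1$ and $0\le j\le J$, define the *level*
$$b(r,j)=DT\Big(\frac{9T}R\Big)^{r-1}(r-1)!\;e^{(r-1)j/J}.$$
Since $T\ge R$ and $q!\ge(q/e)^q$,
$$b(r,j)\ge DT,\qquad b(r+1,j)\le\frac{25rT}R\,b(r,j),\qquad b(R-1,0)\ge DT^{R-1}.\tag{4}$$
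For fixed $r$, the levels $b(r,1),\dots,b(r,J)$ form a geometric progression. Those that are at most $P$ have sum at most $P(1+2J/r)$. Hence, for $r\le R$ and every $P>0$,
$$\sum_{j\in[J]:\ b(r,j)\le P}b(r+1,j)\le25P\Big(T+\frac{2JT}R\Big).\tag{5}$$
This inequality is the source of the saving.

A *cell* is a set of coordinates. Each round $r=1,\dots,R-1$ produces a list $\mathcal L_r$ of disjoint cells. Every listed cell has a *rank* in $[J]$.

1. **Split.** In round 1, partition $[n]$ into $K\lceil w^5\rceil$ children, each of level $DT$. In round $r\ge2$, partition every cell of $\mathcal L_{r-1}$ of rank $j$ into $\lceil e^{5b(r,j)}\rceil$ children, each of rank $j$ and level $b(r,j)$. Coordinates choose their children independently and uniformly. Write $b(c)$ for the level of a child $c$.
2. **Estimate.** Draw fresh vectors $\gamma_i\sim\mathcal N(0,\mathrm{Id}_3)$. For each child $c$, compute an estimate $\tilde Y_c$ of $Y_c=\sum_{i\in c}x_i\gamma_i$ as in Section 3.2.
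3. **Keep.** Let $\mathcal L_r$ consist of the children with $\|\tilde Y_c\|\ge1/r$. In round 1, give them distinct ranks, and abort if there are more than $J$ of them.

Round $R$ recovers $x$ on the union of the cells of $\mathcal L_{R-1}$.

The *top* of a cell $c$ is a coordinate maximizing $|x_i|$ in $c$, with ties broken by index. Let $\tau_c$ be that maximum, with $\tau_c=0$ if $c$ is empty. Let $c^-$ be $c$ without its top. We write $x_c$ for the restriction of $x$ to $c$, and $\mu(c)$ for $\mu(x_c)$.

**Definition (good list).** The list $\mathcal L_r$ is *good* if:

- (G1) its ranks are distinct after at most $rf$ cells are removed;
- (G2) $\sum_{c\in\mathcal L_r}e^{4b(c)}\mu(c^-)^2\le Kw^{-1/2}$;
- (G3) at most $f$ of its cells have $\tau_c<w^{-1/4}$.

A good list has at most $2J$ cells. By Cauchy–Schwarz and the bound $\mu(c)\le1+\mu(c^-)$, it satisfies
$$\sum_{c\in\mathcal L_r}e^{2b(c)}\mu(c^-)=O(Kw^{-1/4}),\qquad\sum_{c\in\mathcal L_r}\mu(c)^2=O(K).\tag{6}$$

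### 3.2 Sketches for estimating the cells

We estimate the three components of $Y_c$ separately. Each uses Lemma 4 followed by Lemma 5, with both matrices applied in the same round.

**Lemma 8.** *Suppose that $r=1$, or that $2\le r\le R-1$ and $\mathcal L_{r-1}$ is good. The estimates of round $r$ can be computed from $O(KT)$ measurements if $r=1$, and from $O(T+KT/R)$ measurements otherwise, with the following guarantee.*

*There is an event $\mathcal E_r$, determined by the randomness other than this round's matrices $G'$. It has probability at least $0.99$ if $r=1$, and $1-O(w^{-0.15})$ otherwise. For every fixing of that randomness in $\mathcal E_r$, every child $c$ and every $s\ge1$,*
$$\Pr_{G'}\big[\|\tilde Y_c-Y_c\|>s/(2r)\big]\le6e^{-8sb(c)}.\tag{7}$$

*Proof.* Within this proof, $Y_c$ and $\gamma_i$ denote one scalar component. It suffices to show that its error exceeds $s/(4r)$ with probability at most $2e^{-8sb(c)}$.

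*The first round.* Let $y=(Y_c)_c$. Since $\mathbb E\mu(y)\le K$, we have $\mu(y)\le1000K$ with probability at least $0.999$. Apply Lemma 4 to the class of $1000K$-sparse vectors, with $\eta=\sqrt{1000K}$ and $i_0=7$. By (1) there are $\exp(O(KDT))$ supports, so we can take $a=\Theta(KDT)$. The resulting error has norm $O(\sqrt K)$. Lemma 5 with $\Delta=1/4$ and $m'=\Theta(KDT)$ gives the claim.

*Later rounds.* Write $b_j=b(r-1,j)$ and $b'_j=b(r,j)$. We sketch the vector $y$ whose entry at a child $c$ of rank $j$ is
$$y_c=e^{b_j}Y_c .$$
For each rank occurring in $\mathcal L_{r-1}$, choose one cell of that rank as its representative. Put $F=(R+3)f$. Let $\mathcal K$ consist of all sums $v'+v''$ such that:

- $v'$ is supported on the children of representatives, with at most one nonzero entry per representative;
- a nonzero entry of $v'$ of rank $j$ has magnitude at least $e^{b_j/2}$;
- $v''$ has at most $F$ nonzero entries.

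We first show that $y$ is close to $\mathcal K$. Write $y=y^{\rm top}+y^{\rm rest}$, where $y^{\rm top}$ is the contribution of the tops of the parent cells. By (6), $\mathbb E\mu(y^{\rm rest})=O(Kw^{-1/4})$. The expected number of these tops $i$ with $|\gamma_i|<w^{-1/4}$ is also $O(Kw^{-1/4})$. With probability $1-O(w^{-0.15})$, both quantities are at most $f$.

If a top $i$ of rank $j$ has $|x_i|,|\gamma_i|\ge w^{-1/4}$, its contribution has magnitude at least $e^{b_j}w^{-1/2}\ge e^{b_j/2}$. By (G1) and (G3), all but $(R+2)f$ tops have this property and lie in a representative. Hence some $u\in\mathcal K$ satisfies $\|y-u\|\le\sqrt f\le\eta:=\sqrt K$.

Next we count candidates. Let $i\ge i_0:=\lceil b_0/4\rceil$, and let $v=v'+v''\in\mathcal K$ satisfy $\|v-u\|\le e^{i+1}\sqrt K$. The support of $u$ is fixed. We describe the rest of the support of $v-u$ in two parts.

The first part consists of the entries of $v'$ with $b_j\le8i$. By (5), the number of choices for their positions is at most
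$$\exp\Big(6\sum_{j\in[J]:\,b_j\le8i}b'_j\Big)=\exp\big(O(i(T+KT/R))\big).$$

Now consider an entry of $v'$ with $b_j>8i$ that lies outside the supports of $u$ and $v''$. It contributes at least $e^{b_j}\ge e^{2i+2}w^{1/2}$ to $\|v-u\|^2$. So there are at most $Kw^{-1/2}\le F$ such entries. Together with the support of $v''$, they form the second part, of size at most $2F$.

There are at most $2Je^{6b'_J}$ children. By (1) with $z=e^{-6b'_J}$, the second part has at most $\exp(12Fb'_J+2J)$ choices. We have $b'_J\le25Te^Rb_0$, and $25Te^RF\le K$ for large $D$. The number of choices is therefore $\exp(O(Ki))$.

All these supports have size $O(K)$, and $K\le KT/R$. So Lemma 4 applies with some $a=O(T+KT/R)$, which we take to be at least $DT$. Except with probability $1/w$, it gives error at most $E=4e^{b_0/4}\sqrt K$.

Apply Lemma 5 with $m'=K$ and $\Delta=4e^{b_0/4}$, and put $\tilde Y_c=e^{-b_j}\tilde y_c$. Then
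$$\Pr\big[|\tilde Y_c-Y_c|>s/(4r)\big]\le2\exp\Big(-\frac{c_0s\,e^{3b_j/4}}{16R}\Big)\le2e^{-8sb'_j}.$$
The last step uses $b'_j\le25Tb_j$ and $b_j\ge DT$. Let $\mathcal E_r$ be the event that the norm bounds above hold for all three components. ∎

### 3.3 Maintaining the list and recovering the vector

**Lemma 9.** *Under the hypothesis of Lemma 8, the probability that $\mathcal E_r$ holds and $\mathcal L_r$ is good is at least $0.97$ if $r=1$, and $1-O(R^4w^{-0.15})$ otherwise.*

*Proof.* We count kept children only on the event $\mathcal E_r$. Call a child *inaccurate* if its error exceeds $1/(2r)$. By (7), the expected number of inaccurate children is $O(K/w)$. Every other kept child has $\|Y_c\|\ge1/(2r)$. Given the partition, the second and fourth moments of $Y_c$ show that
$$\Pr[\|Y_c\|\ge1/(2r)]\le\min\{12r^2\mu(c),\ 240r^4\|x_c\|^4\}.\tag{8}$$

*(G1).* In round 1, the expected number of kept children is at most $13K$. It exceeds $J$ with probability at most $0.01$.

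In a later round, consider the kept children that do not contain their parent's top. By (6) and (8), their expected number is $O(R^2Kw^{-1/4})$. It exceeds $f$ with probability $O(R^2w^{-0.15})$. The other kept children have distinct parents, so (G1) follows from (G1) for the previous list.

*(G2).* Put $\mu_i=\min\{1,x_i^2\}$. The top of $c$ maximizes $\mu_i$, so
$$\mu(c^-)^2\le\sum_{i\ne i'\in c}\mu_i\mu_{i'},$$
where the sum is over ordered pairs. If a cell $p$ is split into $B$ children, it follows that $\mathbb E\sum_c\mu(c^-)^2\le\mu(p)^2/B$. Using (3) in round 1 and (6) afterwards, we obtain
$$\mathbb E\sum_{\text{all children }c}e^{4b(c)}\mu(c^-)^2=O(K/w).\tag{9}$$
So (G2) fails with probability $O(w^{-1/2})$.

*(G3).* If $\tau_c<w^{-1/4}$, then $\|x_c\|^4\le2w^{-1/2}\mu(c)+2\mu(c^-)^2$. By (8) and (9), the expected number of such kept children is $O(R^4Kw^{-1/2})$. Markov's inequality finishes the proof. ∎

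*Proof of Theorem 7.* For large $D$, with probability at least $0.95$, condition (3) holds, every $\mathcal E_r$ holds, and every list is good.

We bound the energy that is discarded. Suppose $x_i\ne0$ and $i$ lies in a child $c$ in round $r$. If $\|Y_c\|\ge2/r$, then discarding $c$ requires an error larger than $\|Y_c\|/2$. On $\mathcal E_r$, inequality (7) with $s=r\|Y_c\|$ bounds the probability of this by $4/(r\|Y_c\|)^2$. The same bound is trivial if $\|Y_c\|<2/r$.

Since $\mathbb E[1/\chi_3^2]=1$, the probability that $\mathcal E_r$ holds and $i$ is discarded in round $r$ is at most $4/(r^2x_i^2)$. So the expected energy discarded from the $k$ largest entries, before any failure occurs, is at most $4k\sum_rr^{-2}\le8k$. It is at most $800k$ with probability at least $0.99$.

In the last round, let $z$ be $x$ restricted to the union of $\mathcal L_{R-1}$, and let $W=e^{b(R-1,0)}$. By (6), $\mu(Wz)\le3J$. Apply Lemma 4 to $Wz$, using the class of $3J$-sparse vectors supported on this union, with $\eta=\sqrt{3J}$ and $i_0=\lfloor b(R-1,0)/2\rfloor$.

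By (1) there are $\exp(O(KL))$ supports. We have $L\le T^R$, and $i_0\ge T^{R-1}$ by (4). Hence some $a=O(KT)$ with $a\ge DT$ suffices. Output $\hat x=v/W$. Except with probability $1/w$,
$$\|\hat x-z\|^2\le12J/W\le k .$$

Altogether, with probability at least $0.9$,
$$\|\hat x-x\|^2=\|x-z\|^2+\|\hat x-z\|^2\le\|x_{-k}\|^2+801k\le(1+\varepsilon)\|x_{-k}\|^2 .$$
The first and last rounds cost $O(KT)$ measurements each. Every other round costs $O(T+KT/R)$. The total is $O((k+R)T)$. ∎

## 4 Recovery lower bounds for few rounds

### 4.1 Lower Bound Techniques

We plant $k$ spikes in Gaussian noise and track how much is known about their positions. As in [PW13, KP19], this knowledge limits the weight that the next round can put on the spikes. That weight in turn limits what the round reveals.

The obstacle for large $k$ is that earlier answers correlate the spikes. Their contributions may then add coherently, and the direct estimate loses $\log k$ bits per measurement. We remove this loss by symmetrization. After the execution is over, we reveal the positions of a random half of the spikes. The contribution of this half predicts the contribution of the other half, up to a sum with independent signs. To allow choices made after the execution, we prove pointwise likelihood inequalities that hold for all subsets at once.

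Every scheme has $m\ge k$, because it must recover exactly a Gaussian vector supported on $k$ fixed coordinates. Let $N=\lfloor n/k\rfloor$, so that $\ln N\ge L/2$. Both of our lower bounds are immediate if $m>k\sqrt N$. We therefore assume
$$k\le m\le k\sqrt N .$$

**The hard distribution.** Use $kN$ coordinates, indexed by $[k]\times[N]$, and set the others to zero. Let
$$x=\xi+\sqrt{AN}\sum_{j=1}^k\alpha_je_{(j,i_j)},\qquad A=2\cdot10^9(2+\varepsilon)^2 .$$
Here $\xi$ and $\alpha$ are standard Gaussian vectors, each $i_j$ is uniform in $[N]$, and all are independent.

Fix the coins of the scheme so that it succeeds with probability at least $3/4$ on this distribution. By Gram–Schmidt, we may assume that its $m$ rows are orthonormal. Let $\hat\imath_j$ be a position maximizing $|\hat x|$ in block $j$. Append a fictitious round $R+1$ with the $k$ rows $e_{(j,\hat\imath_j)}$. Its answers are never used.

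Stack the matrices of the first $r$ rounds. Let $u_j^r$ be column $(j,i_j)$ of this stack, multiplied by $\sqrt{AN}$. For $r\le R$, the answers so far form the vector
$$y^r=\sum_j\alpha_ju_j^r+g^r .$$
By orthonormality, each round's noise is standard Gaussian, conditionally on the spikes and the earlier answers. Note that $u_j^r$ is a function of $i_j$ and $y^{r-1}$.

The weight placed on spike $j$ is measured by
$$\beta_j(r)=\ln\Big(1+\frac km\|u_j^r\|^2\Big),$$
which is nondecreasing in $r$, with $\beta_j(0)=0$. For $U\subseteq[k]$, define
$$\Gamma_U^r=\mathrm{Id}+\sum_{j\in U}u_j^r(u_j^r)^\top,\qquad\|v\|_{U,r}^2=v^\top(\Gamma_U^r)^{-1}v .$$

Both lower bounds are deductions from the following theorem.

**Theorem 10.** *Some outcome of the experiment has these three properties.*

1. *There is a set $\mathcal G\subseteq[k]$ of size at least $3k/4$ on which $\beta_j(R+1)\ge\frac12\ln N$.*
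2. *We have $\sum_j\beta_j(1)=O(kR)$.*
3. *Let $S,\mathcal H\subseteq[k]$ be disjoint, and let $t_j\in\{0,\dots,R\}$ for $j\in S$. Suppose that $B_1,\dots,B_R\ge0$ satisfy $\frac km\|u_j^r\|_{\mathcal H,r}^2\le e^{B_r}$ whenever $j\in S$ and $1\le r\le t_j$. Then*
$$\sum_{j\in S}\beta_j(t_j+1)\le4\sum_{r=1}^Rm_rB_r+O(mR^2).\tag{10}$$

Let $p_U^r$ be the density of $y^r$ given $(i_j)_{j\in U}$, evaluated at the actual outcome, with $p_U^0=1$. Put
$$H(U,r)=\ln\big(p_{[k]}^r/p_U^r\big).$$
Then $H(U,0)=0$ and $H([k],r)=0$.

**Lemma 11.** *With probability at least $0.99$, for all disjoint $U,S\subseteq[k]$ and all $0\le r\le R$,*
$$\sum_{j\in S}\beta_j(r+1)\le H(U,r)-H(U\cup S,r)+O(kR).$$

*Proof.* Fix $y^r$. This fixes the first $r+1$ matrices, whose squared Frobenius norms sum to at most $m+k\le2m$. Hence the uniform averages of $\frac km\|u_j^{r+1}\|^2$ over $i_j$ sum to at most $2Ak$. It follows that the uniform average of $\prod_{j\in S}e^{\beta_j(r+1)}$ over $(i_j)_{j\in S}$ is at most $e^{2Ak}$.

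Multiplying by $p_U^r/p_{U\cup S}^r$ changes the measure to one in which these positions are uniform and independent of $y^r$. Therefore
$$\mathbb E\Big[\frac{p_U^r}{p_{U\cup S}^r}\prod_{j\in S}e^{\beta_j(r+1)}\Big]\le e^{2Ak}.$$
Apply Markov's inequality and a union bound over the $3^k(R+1)$ choices. ∎

**Lemma 12.** *With probability at least $0.99$, for all $U\subseteq[k]$ and all $1\le r\le R$,*
$$H(U,r)-H(U,r-1)\le2m_r\ln\big(1+\|y^r\|_{U,r}^2/m\big)+O(mR).$$

*Proof.* We may assume $m_r\ge1$. Given the positions and amplitudes, the density of $y^r$ is the standard Gaussian density at $y^r-\sum_j\alpha_ju_j^r$. Once $y^r$ and the positions are fixed, so are the vectors $u_j^r$. Integrating over $\alpha$ shows that $p_{[k]}^r$ equals the $\mathcal N(0,\Gamma_{[k]}^r)$ density at $y^r$.

For a $\mathcal N(0,\Gamma_U^r)$ vector, let $\nu_U$ and $\Sigma_U$ be the conditional mean and covariance of the last $m_r$ coordinates, given that the others equal $y^{r-1}$. Both depend only on $y^{r-1}$ and $(i_j)_{j\in U}$. Schur complements are monotone, so $\Sigma_{[k]}\succeq\Sigma_U$. Consequently
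$$p_{[k]}^r/p_{[k]}^{r-1}\le\det(2\pi\Sigma_U)^{-1/2}.$$

For an integer $s\ge0$, let $q_s$ be the $\mathcal N(\nu_U,e^s\Sigma_U)$ density at the answers of round $r$. Their true conditional density, given $y^{r-1}$ and $(i_j)_{j\in U}$, is $p_U^r/p_U^{r-1}$. Hence $\mathbb E[q_s\,p_U^{r-1}/p_U^r]=1$. By Markov's inequality and a union bound, with probability at least $0.99$,
$$p_U^r/p_U^{r-1}\ge e^{-s-O(kR)}q_s\qquad\text{for all }U,r,s .$$

Put $Z=\|y^r\|_{U,r}^2$. The quadratic form of the conditional Gaussian is at most the full quadratic form $Z$, so
$$q_s\ge\det(2\pi\Sigma_U)^{-1/2}\exp\big(-sm_r/2-e^{-s}Z/2\big).$$
The increment of $H$ is therefore at most $s+sm_r/2+e^{-s}Z/2+O(kR)$. Take $s=\lceil\ln(1+Z/m)\rceil$. ∎

*Proof of Theorem 10.* By Markov's inequality, each of the following holds with probability at least $0.99$:
$$\|\xi\|^2\le100kN,\quad\|\alpha\|^2\le100k,\quad\|g^R\|^2\le100m,\quad\#\{j:|\alpha_j|<10^{-3}\}\le k/10 .$$
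Fix an outcome on which these four events hold, the scheme succeeds, and the conclusions of Lemmas 11 and 12 hold.

*Property 1.* Since $\|x_{-k}\|\le\|\xi\|$, we have $\|\hat x-(x-\xi)\|^2\le100(2+\varepsilon)^2kN$. A block with $\hat\imath_j\ne i_j$ contributes at least $AN\alpha_j^2/2$ to the left side. By the choice of $A$, at most $k/10$ such blocks have $|\alpha_j|\ge10^{-3}$. So at least $4k/5$ blocks have $\hat\imath_j=i_j$. Each of them satisfies $e^{\beta_j(R+1)}\ge ANk/m\ge\sqrt N$.

*Property 2.* This is Lemma 11 with $r=0$.

*Property 3.* With the outcome fixed, draw independent uniform signs $\sigma_j$ for $j\in S$. For $0\le r\le R+1$, set
$$S_r=\{j\in S:t_j\ge r\},\qquad U_r=[k]\setminus\{j\in S_r:\sigma_j=1\}.$$
Apply Lemma 11 at time $r$ to $U_r$ and $U_{r+1}\setminus U_r$, and sum over $0\le r\le R$. Since $U_{R+1}=[k]$, regrouping the terms gives
$$\sum_{j\in S:\,\sigma_j=1}\beta_j(t_j+1)\le\sum_{r=1}^R\big(H(U_r,r)-H(U_r,r-1)\big)+O(kR^2).\tag{11}$$

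We can write
$$y^r=\sum_{j\in S_r}\sigma_j\alpha_ju_j^r+\sum_{j\in U_r}\alpha'_ju_j^r+g^r,$$
where $\alpha'_j=2\alpha_j$ for $j\in S_r\cap U_r$, and $\alpha'_j=\alpha_j$ otherwise. By (2), the sum of the last two terms has squared $\|\cdot\|_{U_r,r}$-norm at most $4\|\alpha\|^2+\|g^r\|^2=O(m)$.

Since $\mathcal H\subseteq U_r$, the norm $\|\cdot\|_{U_r,r}$ is at most $\|\cdot\|_{\mathcal H,r}$, which does not depend on the signs. Thus
$$\mathbb E_\sigma\|y^r\|_{U_r,r}^2\le2\sum_{j\in S_r}\alpha_j^2\|u_j^r\|_{\mathcal H,r}^2+O(m)=O(me^{B_r}).$$
By Lemma 12 and Jensen's inequality, the $r$-th increment in (11) has expectation at most $2m_rB_r+O(mR)$. The left side of (11) has expectation equal to half the left side of (10). ∎

### 4.2 Lower bound for $R$ rounds

We apply Theorem 10 with $\mathcal H=\emptyset$, and follow the spikes whose weight stays small.

*Proof of the lower bound in Theorem 1.* Put $d=\max\{1,k/(4R)\}$ and $m'_r=m_r+m/R$. For a large constant $C$, define
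$$B_1=CR^3,\qquad B_{r+1}=\Big(1+\frac{4m'_r}d\Big)B_r=B_1+\frac4d\sum_{s\le r}m'_sB_s .$$
Let $V_0=[k]$ and $V_r=\{j\in V_{r-1}:\beta_j(r)\le B_r\}$. We claim that
$$\sum_{j\in V_r}\beta_j(r+1)\le dB_{r+1}\qquad(0\le r\le R).$$

For $r=0$ this follows from property 2. For $r\ge1$, use (10) with $S=V_r$ and every $t_j=r$, taking the bounds for rounds after $r$ to be zero. The term $O(mR^2)$ is at most $(m/R)B_1$, which proves the claim.

By the claim, $|V_r\setminus V_{r+1}|<d$. If $d=1$, no spike is ever removed. Otherwise at most $(R+1)k/(4R)\le k/2$ spikes are removed in total. In both cases $V_{R+1}$ meets $\mathcal G$.

Now $\sum_rm'_r=2m$ and $dR\ge(k+R)/5$. The AM–GM inequality gives
$$\tfrac12\ln N\le B_{R+1}\le CR^3\Big(1+\frac{40m}{k+R}\Big)^R .$$
Taking $R$-th roots, we get $L^{1/R}\le C'(1+m/(k+R))$ for a constant $C'$.

If $L^{1/R}\ge2C'$, this is the required bound. Otherwise $R\le L^{1/R}<2C'$, and the bound follows from $m\ge k$. ∎

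## 5 Recovery with many rounds

The bound of Section 4.2 says nothing once $R$ is of order $\ln L$. To go further, we use the unknown amplitudes. If the column of one spike is nearly spanned by other columns, then their amplitudes act as noise that hides it. Few spikes can avoid being hidden, by an averaging argument like that of [KMW18, Section 4.1]. We use it in the form of the uniform sampling bound for leverage scores [CLM+15].

Fix the outcome given by Theorem 10, and let $\mathcal H$ be a uniformly random subset of $[k]$. A *window* is a set of rounds $W=\{a+1,\dots,b\}\subseteq[R]$. Write $m_W=\sum_{r\in W}m_r$. Call $j\notin\mathcal H$ *exposed* in $W$ if
$$\frac km\|u_j^r\|_{\mathcal H,r}^2>Re^{\beta_j(a)}\qquad\text{for some }r\in W .$$

**Lemma 13.** *The expected number of spikes exposed in $W$ is at most $2(m_W+k/R)$.*

*Proof.* Let $d_j^2=\frac mke^{\beta_j(a)}$, so that $d_j\ge\max\{1,\|u_j^a\|\}$. Let $P$ be the diagonal matrix that multiplies the coordinates of rounds $1,\dots,a$ by $R^{-1/2}$ and fixes the others. Put $v_j=Pu_j^b/d_j$. Call $j$ *large* if
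$$v_j^\top\Big(\mathrm{Id}+\sum_{l\in\mathcal H\setminus\{j\}}v_lv_l^\top\Big)^{-1}v_j>1 .$$

Suppose $j\notin\mathcal H$ is not large. By (2), $v_j=\sum_{l\in\mathcal H}\gamma_lv_l+e$ with $\|\gamma\|^2+\|e\|^2\le1$. Hence
$$u_j^b=\sum_{l\in\mathcal H}\frac{\gamma_ld_j}{d_l}u_l^b+d_jP^{-1}e .$$
Restrict this identity to the first $r$ rounds and apply (2) again. This gives $\|u_j^r\|_{\mathcal H,r}^2\le Rd_j^2$ for all $r\le b$. So every exposed spike is large.

Whether $j$ is large is independent of whether $j\in\mathcal H$. The expected number of large spikes outside $\mathcal H$ therefore equals the expected number inside $\mathcal H$.

Let $M=\sum_{l\in\mathcal H}v_lv_l^\top$. By the Sherman–Morrison formula, a large $j\in\mathcal H$ has $v_j^\top(\mathrm{Id}+M)^{-1}v_j>1/2$. These quantities sum over $\mathcal H$ to the trace of $M(\mathrm{Id}+M)^{-1}$. This matrix is dominated by both $\mathrm{Id}$ and $M$. So its diagonal entries sum to at most $m_W$ on the rounds of $W$, and to at most $k/R$ on the earlier rounds. ∎

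*Proof of Theorem 2.* Let $m=tk$, and let $\rho=Ct$ for a large constant $C$. Put $\lambda_\ell=R^2\rho^\ell$. Let $Q\ge0$ be the least integer with $\lambda_{Q+1}\ge\frac12\ln N$. It suffices to prove
$$Q=O(t\ln(2R)),$$
because $\ln\ln N\le\ln(2R^2)+(Q+1)\ln\rho$.

For $j\in\mathcal G$ and $0\le\ell<Q$, consider the interval of rounds
$$I_{j,\ell}=\{r\in[R]:\lambda_\ell<\beta_j(r)\le\lambda_{\ell+1}\}.$$
Suppose it is nonempty. Choose $h$ with $2^h\le|I_{j,\ell}|<2^{h+1}$, and let $a$ be the largest multiple of $2^h$ that is less than $\min I_{j,\ell}$. Assign to $(j,\ell)$ the window
$$W_{h,a}=\{a+1,\dots,\min\{R,a+3\cdot2^h\}\}.$$
This window contains $I_{j,\ell}$, and $\beta_j(a)\le\lambda_\ell$.

Call $(j,\ell)$ *charged* if $j$ is exposed in its assigned window. For fixed $j$ the intervals $I_{j,\ell}$ are disjoint, so each index $(h,a)$ is assigned to at most three values of $\ell$. There are at most $4R$ indices $(h,a)$. For fixed $h$, each round lies in at most three windows. By Lemma 13, the expected number of charged pairs is at most
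$$6\sum_{h,a}\Big(m_{W_{h,a}}+\frac kR\Big)\le18m(1+\log_2R)+24k .\tag{12}$$

Now fix $\ell$. Let $S$ be the set of $j\in\mathcal G\setminus\mathcal H$ for which $(j,\ell)$ is not charged. For $j\in S$, let $t_j$ be the last $r\in\{0,\dots,R\}$ with $\beta_j(r)\le\lambda_{\ell+1}$. Since $\lambda_{\ell+1}<\frac12\ln N$, we have $\beta_j(t_j+1)>\lambda_{\ell+1}$.

If $1\le r\le t_j$, then either $\beta_j(r)\le\lambda_\ell$ or $r\in I_{j,\ell}$. In both cases
$$\frac km\|u_j^r\|_{\mathcal H,r}^2\le Re^{\lambda_\ell}\le e^{2\lambda_\ell}.$$
By (10),
$$|S|\,\rho\lambda_\ell\le8m\lambda_\ell+O(mR^2)=O(m\lambda_\ell).$$
For large $C$ this gives $|S|\le k/8$.

Finally, $\mathbb E|\mathcal G\setminus\mathcal H|\ge3k/8$. So the expected number of charged pairs is at least $Qk/4$. Comparing with (12) proves the bound on $Q$. ∎

## 6 Further Directions

It would be useful to attain the bound of Theorem 1 with a polynomial-time decoder. The candidate class in Lemma 8 has a layered structure, which suggests decoding one scale at a time.

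We have also treated $\varepsilon$ and the failure probability as constants. We do not determine the optimal dependence on either of them for a given number of rounds.

## A Proofs from Section 2

*Proof of Lemma 4.* Put $m=8a$. Output any $v\in\mathcal K$ with $\|Gv-Gy\|\le2\eta\sqrt m$, or zero if there is none. By Gaussian concentration, $u$ qualifies except with probability $e^{-m/2}$. When it does, the output satisfies $\|G(v-u)\|\le4\eta\sqrt m$.

Suppose that $e^i\eta<\|v-u\|\le e^{i+1}\eta$ for some $i\ge i_0$. Then on one of at most $e^{ai}$ fixed subspaces, the smallest singular value of $G$ is at most $4e^{-i}\sqrt m$. By Lemma 3, and since $i\ge7$, this has probability at most
$$e^{ai}(8e^{1-i})^{4a}\le e^{-ai}.$$
The total failure probability is at most $e^{-4a}+\sum_{i\ge7}e^{-ai}\le e^{-a}$. ∎

*Proof of Lemma 5.* Let $z=y-v$. The error $\tilde y_i-y_i$ is the average of $m'$ independent copies of $g_i\langle g,z\rangle-z_i$, where $g$ is a Gaussian vector. This variable is centered and has subexponential norm $O(E)$. Bernstein's inequality [Ver18, Section 2.8] bounds the probability of an error larger than $\tau$ by
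$$2\exp\big(-c_0m'\min\{\tau^2/E^2,\ \tau/E\}\big).$$
For $\tau=s\Delta$, the minimum is at least $s\Delta^2/E^2$. ∎

*Proof of Lemma 6.* Sample each coordinate independently with probability $1/(1000k)$. Let $Y$ be the sum of the sampled entries, multiplied by independent standard Gaussians.

With probability at least $0.999$, none of the $k$ largest entries is sampled. By Markov's inequality, with probability at least $0.999$, the squared contribution of the other entries is at most $\|x_{-k}\|^2/k$. This gives the first condition.

The second condition is automatic if $x$ is $C_0k$-sparse. Otherwise choose $s>0$ with $\mu(x/s)=C_0k$. The sampled mass of $x/s$ has mean $C_0/1000$ and variance at most its mean. So it is at least $C_0/2000$, except with probability $4000/C_0$.

In that case $Y$ is conditionally Gaussian with variance at least $C_0s^2/2000$. Hence $|Y|\ge s$, except with probability $\sqrt{2000/C_0}$. Since $|Y|\ge s$ implies $\mu(x/Y)\le C_0k$, a large enough $C_0$ completes the proof. ∎
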